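\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\rmd}{\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\RS}{\mathrm{RS}}

\title{How abundant are good interpolators\\ at an arbitrary sampling ratio?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
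\maketitle

\begin{abstract}
Consider the unit norm linear classifiers in $\R^d$ that fit $n\approx\alpha d$ samples from a Gaussian mixture or a logistic model with margin $\kappa$. For small $\alpha$, Chen and El Alaoui proved a quenched large deviation principle for the performance of a uniformly random such classifier. We prove one for every signal-to-noise ratio, every real $\kappa$ and every $\alpha$ below the interpolation threshold, and we determine this threshold. The rate function is given by a Parisi-type formula. It always has a unique optimizer, so the generalization error of a random interpolator concentrates throughout the interpolation regime, including at negative margin.

We also show that the replica-symmetric rate function of Chen and El Alaoui is exact for $\alpha\le2$, and that the constant $2$ is optimal. For $\kappa\ge0$ their formula gives the correct volume and typical performance up to the threshold. For every $\kappa<0$ it gives the wrong volume near the threshold.
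\end{abstract}

\tableofcontents

\section{Introduction}
When many classifiers fit a training set perfectly, the one returned by an algorithm may generalize well for two reasons. Either most interpolators do, or the algorithm selects an unusual one. To tell these apart one needs the distribution of the generalization error over the whole set of interpolators. Theisen, Klusowski and Mahoney~\cite{TKM} conjectured that this distribution concentrates.

Chen and El Alaoui~\cite{CE} studied the question for linear classification with margin $\kappa$ and signal-to-noise ratio $\lambda$, in the limit $n/d\to\alpha$. Their main theorem is a large deviation principle (LDP) for the overlap between a uniform interpolator and the signal. It assumes that $\alpha$ is below a small constant $\alpha_0(\lambda,\kappa_+)$ and that the overlap stays away from $\pm1$. The rate function is replica-symmetric (RS), and in this range it has a unique optimizer.

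We remove both restrictions. The LDP holds up to the value $\alpha_\star$ at which interpolators cease to exist, and we give a formula for $\alpha_\star$ (Theorem~\ref{thm:main}). The rate function has a unique optimizer in this entire range (Theorem~\ref{thm:unique}), which proves the concentration conjecture for both models. For $\kappa<0$ the feasibility problem is not convex, and uniqueness comes from a concavity property of the limiting formula.

The RS formula itself does not extend this far. It is exact for $\alpha\le 2$. At $\kappa=0$ and any $\alpha\in(2,\alpha_\star)$, however, it assigns a finite rate to a range of overlaps that no interpolator attains (Theorem~\ref{thm:RS}).

\section{Settings}
We work on the unit sphere $\mathbb S^{d-1}$ with its uniform probability measure $\omega_d$. (The areas in~\cite{CE}, on the sphere of radius $\sqrt d$, are larger by a factor $(2\pi e)^{d/2+o(d)}$.) Let $n=\lfloor\alpha d\rfloor$ and $\lambda>0$, and take the signal direction to be $e_1$. The i.i.d.\ data $(X_i,y_i)_{i\le n}$ follow one of two laws.
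\begin{enumerate}
\item \textbf{Gaussian mixture:} $y_i$ is a uniform sign and $X_i\mid y_i\sim N(\sqrt\lambda\,y_ie_1,I_d)$.
\item \textbf{Logistic model:} $X_i\sim N(0,I_d)$ and $\P(y_i=\pm1\mid X_i)=\varphi(\pm\sqrt\lambda X_{i1})$, where $\varphi(s)=1/(1+e^{-s})$.
\end{enumerate}
Let $M$ be the matrix with rows $M_i=y_iX_i=(s_i,g_i)$. Here $g_i\sim N(0,I_{d-1})$ is independent of $s_i$. The $s_i$ are copies of a variable $S$ whose density with respect to $N(0,1)$ is, respectively,
\begin{equation}\label{eq:w}
w(s)=e^{\sqrt\lambda s-\lambda/2}\qquad\text{or}\qquad w(s)=2\varphi(\sqrt\lambda s).
\end{equation}
The generalization error of $\theta$ is a decreasing function of its overlap $\theta_1$. For $I\subseteq[-1,1]$ put
\[
S_\kappa(I)=\{\theta\in\mathbb S^{d-1}:\ \theta_1\in I,\ M_i\cdot\theta\ge\kappa\text{ for all }i\le n\},
\]
and let $\mu_{X,y}$ be the uniform measure on $S_\kappa=S_\kappa([-1,1])$.

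An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-e^{-d/C}$ for large $d$, with $C$ independent of $d$. All intervals have positive length. We write $Z,G$ for standard normal variables independent of everything else, $\cN(v)=\P(Z\ge v)$, and $\cA=-\cN'/\cN$.

\section{Main results}
Let $B$ be a Brownian motion independent of $S$, and let $\mathcal F_t=\sigma(S,(B_s)_{s\le t})$. For $\xi\in L^2(\mathcal F_1)$ write $\xi_t=\E[\xi\mid\mathcal F_t]$ and $\Gamma_\xi(t)=\E\xi_t^2$. Let $\cD$ be the set of continuous, piecewise affine, concave, nonincreasing functions $D:[0,1]\to[0,\infty)$ with $D(0)>0$. Let $\cD_1$ consist of those equal to $1-t$ near $t=1$. For an affine function $K$ of $S$, define
\begin{gather*}
\|\xi\|_D^2=\frac{\Gamma_\xi(0)}{D(0)}+\int_0^1\frac{\rmd\Gamma_\xi(t)}{D(t)},\qquad
\cE_K(D)=\inf\big\{\|\xi\|_D^2:\ B_1+\xi\ge K\text{ a.s.}\big\},\\
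\cH(D)=\frac12\int_0^1\Big(\frac1{D(t)}-\frac1{1-t}\Big)\rmd t .
\end{gather*}
For $|x|<1$ let $K_x=(\kappa-xS)/\sqrt{1-x^2}$ and
\begin{align}
\phi(x)&=\frac12\log(1-x^2)+\inf_{D\in\cD_1}\Big\{\cH(D)-\frac\alpha2\cE_{K_x}(D)\Big\},\label{eq:phi}\\
\alpha_c(x)&=\inf_{D\in\cD}\ \frac{1}{\cE_{K_x}(D)}\int_0^1\frac{\rmd t}{D(t)},\qquad\qquad
\alpha_\star=\sup_x\alpha_c(x).\label{eq:alphac}
\end{align}
We set $\phi(\pm1)=-\infty$ and $\alpha_c(\pm1)=0$. All statements below hold for both data models.

\subsection{LDP for a uniform interpolator}
\begin{theorem}\label{thm:main}
Fix $\alpha,\lambda>0$ and $\kappa\in\R$. The functions $\alpha_c:[-1,1]\to[0,\infty)$ and $\phi:[-1,1]\to[-\infty,0]$ are continuous, and $\phi(x)>-\infty$ if and only if $\alpha<\alpha_c(x)$. For every interval $I\subseteq[-1,1]$ and every $\eps>0$, the following hold w.o.p.
\begin{enumerate}
\item[(a)] If $\sup_I\phi>-\infty$, then $\big|\frac1d\log\omega_d(S_\kappa(I))-\sup_I\phi\big|\le\eps$.
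\item[(b)] If $\sup_I\phi=-\infty$, then $\omega_d(S_\kappa(I))\le e^{-d/\eps}$.
\item[(c)] If $\alpha>\sup_I\alpha_c$, then $S_\kappa(I)$ is empty.
\end{enumerate}
In particular, w.o.p.\ there is no interpolator if $\alpha>\alpha_\star$. If $\alpha<\alpha_\star$ and $I$ is as in (a), then w.o.p.
\[
\Big|\frac1d\log\mu_{X,y}(\theta_1\in I)-\Big(\sup_I\phi-\max_{[-1,1]}\phi\Big)\Big|\le2\eps .
\]
\end{theorem}

\begin{theorem}\label{thm:unique}
For all $\lambda>0$, $\kappa\in\R$ and $\alpha<\alpha_\star$, the function $\phi$ has a unique maximizer $x_\star$, and $x_\star\in(0,1)$. Moreover $\phi(x)+x^2/2$ is concave on $(0,1)$, and
\[
\phi(x)\le\phi(x_\star)-\tfrac14(x-x_\star)^2\qquad\text{for all }x\in[-1,1].
\]
\end{theorem}

\begin{corollary}
For $\alpha<\alpha_\star$ and $t>0$, w.o.p.\ $\mu_{X,y}(|\theta_1-x_\star|\ge t)\le e^{-dt^2/5}$.
\end{corollary}

The corollary follows by applying both theorems to the two tails. Since $\phi$ is finite near $x_\star$, interpolators that beat the typical one by a fixed amount always exist, and they are always exponentially rare.

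\subsection{LDP for the posterior distribution}
For a Lipschitz function $u$, let $Z_u(I)=\int_{\theta_1\in I}\exp\big(\sum_iu(M_i\cdot\theta)\big)\rmd\omega_d$ and
\[
\phi_u(x)=\frac12\log(1-x^2)+\inf_{D\in\cD_1}\Big\{\cH(D)+\alpha\sup_\xi\Big[\E u\big(xS+\sqrt{1-x^2}(B_1+\xi)\big)-\frac12\|\xi\|_D^2\Big]\Big\}.
\]
The next statement is a step towards Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:soft}
For all $\alpha,\eps>0$ and every interval $I\subseteq[-1,1]$, w.o.p.\ $|\frac1d\log Z_u(I)-\sup_I\phi_u|\le\eps$.
\end{proposition}

Under a uniform prior, the posterior probability of $\{\theta_1\in I\}$ is $Z_u(I)/Z_u([-1,1])$, with $u(z)=\sqrt\lambda z$ or $u(z)=\log\varphi(\sqrt\lambda z)$. So the posterior also satisfies an LDP at every $\alpha$.

\subsection{Comparison with the replica-symmetric formula}
The rate function of~\cite{CE} is built from $\phi_{\RS}(x)=\inf_{q\in[0,1)}\Phi(x,q)$, where
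\begin{equation}\label{eq:Phi}
\Phi(x,q)=\alpha\E\log\cN(V)+\frac{q}{2(1-q)}+\frac12\log\big((1-x^2)(1-q)\big),\qquad V=\frac{K_x-\sqrt qZ}{\sqrt{1-q}}.
\end{equation}
By Lemma~\ref{lem:control}, this is the value of~\eqref{eq:phi} at $D(t)=\min(1-q,1-t)$. Hence $\phi\le\phi_{\RS}$. Let $\alpha_{\RS}=\sup_x1/\E(K_x-Z)_+^2$, which is the value of $\alpha_\star$ when only $D\equiv1$ is allowed in~\eqref{eq:alphac}.

\begin{theorem}\label{thm:RS}
Let $\lambda>0$.
\begin{enumerate}
\item[(a)] If $\alpha\le2$, then $\phi=\phi_{\RS}$ on $(-1,1)$ for every $\kappa\in\R$.
\item[(b)] If $\kappa\ge0$, then $\alpha_\star=\alpha_{\RS}$. For all $\alpha<\alpha_\star$, the point $x_\star$ is the unique maximizer of $\phi_{\RS}$, and $\phi=\phi_{\RS}$ on $(-1,0]\cup[x_\star,1)$.
\item[(c)] If $\kappa=0$, then $\alpha_\star>2$. For each $\alpha\in(2,\alpha_\star)$ there is an interval $I$ on which $\phi_{\RS}$ is finite, although $S_0(I)$ is empty w.o.p.
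\item[(d)] If $\kappa<0$, then $\alpha_\star<\alpha_{\RS}$, and $\max\phi<\sup\phi_{\RS}$ for all $\alpha<\alpha_\star$ close enough to $\alpha_\star$.
\end{enumerate}
\end{theorem}

Thus the volume formula and the LDP in~\cite[Theorem 3.1]{CE} hold with $\alpha_0=\min(2,\alpha_\star)$ and with no restriction on $I$. The number $2$ cannot be replaced by a larger constant, for any $\lambda$.

\section{Related work and discussion}
\paragraph{Interpolating classifiers.}
Besides~\cite{CE,TKM}, the closest work is by Montanari, Zhong and Zhou~\cite{MZZ}. They bound the interpolation threshold and the error of an arbitrary interpolator, with threshold bounds that match as $\kappa\to-\infty$. For $\kappa\ge0$ the threshold is a convex problem and was known~\cite{CS,DKT}. Camilli, Contucci, Gerace and Mingione~\cite{CCGM} give an exact Gaussian mixture free energy for smooth convex losses and log-concave product priors, and upper bounds for nonconvex losses.

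\paragraph{The perceptron model.}
Without signal and for $\kappa\ge0$, Gardner's RS formula was proved in~\cite{ST}; see also~\cite{Tal}. Formulas with replica symmetry breaking were predicted in~\cite{GR,FPSUZ}, and for labeled data in~\cite{MZ2}. The free energy of the spherical perceptron with a bounded continuous potential was determined in~\cite{OAI}, and a sharp feasibility threshold at margin $-1$ was proved in~\cite{OAIjam}. Chen and Mourrat~\cite{CM} develop a Hamilton--Jacobi approach. They also report a formula for the spherical model by Aronow et al., and formulas for i.i.d.\ random Lipschitz potentials by Fu and Sohn. We know these last two works only through~\cite{CM}.

Accordingly, we claim no novelty for the free energy with soft constraints (Theorem~\ref{thm:parisi}), of which Proposition~\ref{prop:soft} is a routine consequence, or for the model without signal. We prove Theorem~\ref{thm:parisi} to keep the paper self-contained. Its upper bound follows~\cite{OAI}, which adapts Mourrat's contact point argument~\cite{Mou}. Its lower bound uses the scheme of Aizenman, Sims and Starr~\cite{ASS}, shortened here by a slicing inequality. The functional $\cE_K$ is a rewriting of the control representation of Auffinger and Chen~\cite{AC}; related martingale formulas appear in~\cite{ES,MZ1}. The new results are Theorems~\ref{thm:main}, \ref{thm:unique} and~\ref{thm:RS}.

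\paragraph{Remaining questions.}
We do not decide whether interpolators exist at exactly $\alpha=\alpha_\star$, and for $\alpha>2$ we do not describe the whole set where $\phi=\phi_{\RS}$. Nor do we prove the numerical comparisons with specific algorithms made in~\cite{CE}.

\section{Proof ideas and roadmap}
On the slice $\theta_1=x$, the interpolators are the solutions of a spherical perceptron with i.i.d.\ margins distributed as $K_x$.

\subsection{Soft constraints}
Appendix~\ref{app:var} shows that the variational formula is continuous and finite exactly below $\alpha_c$. Appendix~\ref{app:parisi} computes the free energy for bounded potentials. For the lower bound, we view the removal of one dimension as the addition of a constraint $g\cdot\sigma=0$. The entropy $\cH$ then comes from the same one-constraint computation as the energy.

\subsection{From soft to hard constraints}
A sample from a soft model with a slightly larger margin has violations of small $\ell_2$ norm. By convex duality a short displacement removes all of them. The Gaussian correlation inequality shows that this repair loses little volume. This is done in Appendix~\ref{app:hard}.

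\subsection{Shape of the rate function}
After a change of time, $\phi$ is locally an infimum of functions whose second derivative involves $\E[w''f'']$, where $f$ solves the Parisi equation. For the mixture, $w''>0$ and $f''\le0$. For the logistic model $w''$ changes sign, and we use that the Parisi equation preserves the inequality $f'''\ge0$ (Appendix~\ref{app:unique}). Appendix~\ref{app:RS} gives an explicit $\xi$ certifying that the RS choice of $D$ is optimal, and a perturbation showing when it is not.

\paragraph{Statement on use of AI:} This paper was written by an AI system. No proof relies on numerical computation.

\appendix

\section{Properties of the variational formula}\label{app:var}
For a probability measure $\zeta$ on $[0,1]$ let $m(t)=\zeta([0,t])$ and
\[
D_\zeta(t)=\int_t^1m(s)\,\rmd s=1-t-\int(q-t)_+\,\zeta(\rmd q).
\]
This identifies $\cD_1$ with the set $\cP$ of finitely supported probability measures on $[0,1)$. Weak convergence of $\zeta$ is equivalent to pointwise convergence of $D_\zeta$. For $c>0$ put
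\[
\cH_c(D)=\frac12\int_0^1\Big(\frac1{c+D(t)}-\frac1{c+1-t}\Big)\rmd t .
\]
Since $D_\zeta\le1-t$, we have $\cH_c(D_\zeta)\uparrow\cH(D_\zeta)$ as $c\downarrow0$.

Given $\zeta\in\cP$ and a potential $U$, define $f(t,h)$ backwards in time from $f(1,\cdot)=U$. If $m$ is constant on $[t,t')$, then
\begin{equation}\label{eq:rec}
f(t,h)=\tfrac1m\log\E\exp\big(mf(t',h+\sqrt{t'-t}\,Z)\big),
\end{equation}
read as a plain expectation when $m=0$. Thus $\partial_tf+\frac12f''+\frac m2f'^2=0$, where primes denote $h$-derivatives. Let $\cV_U(\zeta)=\E f(0,-K)$.

We call $U$ \emph{regular} if it is smooth and bounded with bounded derivatives. The \emph{hard wall} is $U=\log\one_{[0,\infty)}$. Throughout, $\ell$ denotes a regular nonincreasing function whose zero set is $[0,\infty)$.

\subsection{A control representation}
\begin{lemma}\label{lem:control}
Let $\zeta\in\cP$ and $D=D_\zeta$. For regular $U$,
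\begin{equation}\label{eq:control}
\cV_U(\zeta)=\sup_\xi\Big\{\E U(B_1+\xi-K)-\tfrac12\|\xi\|_D^2\Big\}.
\end{equation}
For the hard wall, $\cV_U(\zeta)=-\frac12\cE_K(D)$, and this is the decreasing limit of $\cV_{-\beta\ell}(\zeta)$ as $\beta\to\infty$.
\end{lemma}
\begin{proof}
Let $a$ be adapted with $\E\int ma^2<\infty$, and let $X_t=B_t-K+\int_0^tma$. By It\^o's formula,
\[
\E U(X_1)-\tfrac12\E\int_0^1ma^2=\cV_U(\zeta)-\tfrac12\E\int_0^1m\,(a_t-f'(t,X_t))^2\,\rmd t.
\]
The optimal control $a_t=f'(t,X_t)$ is a martingale, so we may restrict to martingales on $[0,1)$. For such $a$ and $\xi=\int_0^1ma$,
\begin{equation}\label{eq:xi}
\xi_t=\int_0^tma+D(t)a_t,\qquad\rmd\xi_t=D(t)\,\rmd a_t,\qquad\|\xi\|_D^2=\E\int_0^1ma^2 .
\end{equation}
Conversely, if $\|\xi\|_D<\infty$, put $a_t=\xi_0/D(0)+\int_0^t\rmd\xi_s/D(s)$. Then~\eqref{eq:xi} holds and $\E(D(t)a_t)^2\le D(t)\|\xi\|_D^2\to0$, so $\xi=\int_0^1ma$. This proves~\eqref{eq:control}.

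By monotone convergence in~\eqref{eq:rec}, $\cV_{-\beta\ell}$ decreases to the hard wall value $\cV$. It is finite by Jensen's inequality, since $\log\cN(v)\ge-C(1+v^2)$. By~\eqref{eq:control}, $\cV\ge-\frac12\cE_K(D)$. For the converse choose $\xi^\beta$ with
\[
\beta\E\ell(B_1+\xi^\beta-K)+\tfrac12\|\xi^\beta\|_D^2\le-\cV+1/\beta .
\]
These variables are bounded in $L^2$, and $(B_1+\xi^\beta-K)_-\to0$ in probability, hence in $L^1$. A weak limit $\xi$ therefore satisfies $B_1+\xi\ge K$. The norm $\|\cdot\|_D=\sup_{c>0}\|\cdot\|_{D+c}$ is weakly lower semicontinuous, so $\frac12\|\xi\|_D^2\le-\cV$.
\end{proof}

\begin{lemma}\label{lem:shape}
Let $U$ be the hard wall and $\bar q$ the largest atom of $\zeta\in\cP$. All $h$-derivatives of $f$ grow at most polynomially, locally uniformly in $t\in[0,1)$, and
\[
-\frac1{1-\max(t,\bar q)}\le f''\le0,\qquad f'''\ge0,\qquad D_\zeta(t)f'(t,h)\ge\psi(t,h):=\E\big(-h-\sqrt{1-t}\,Z\big)_+ .
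\]
\end{lemma}
\begin{proof}
For $t\ge\bar q$ we have $f=\log\cN(-h/\sqrt{1-t})$. The claims then follow from $\cA'(v)=\cA(v)^2-v\cA(v)$, the inequalities $0<\cA'<1$ and $\cA''>0$ of~\cite{Sam}, and
\[
\E(v-Z)_+=v+\E(Z-v)_+\le\E[Z\mid Z>v]=\cA(v).
\]
Consider one step of~\eqref{eq:rec}, and let $\langle\cdot\rangle$ be the tilted law of $h+\sqrt{t'-t}\,Z$. The step preserves monotonicity, and it preserves concavity by Pr\'ekopa's theorem. The new second derivative is $\langle f''\rangle+m\operatorname{Var}(f')$, so the lower bound on $f''$ is preserved too. Higher derivatives are polynomials in tilted moments of the derivatives of $f(t',\cdot)$. The tilted law is $1$-strongly log-concave with mean $h+m(t'-t)f'(t,h)$, which gives polynomial growth.

Now run $\rmd X=mf'\,\rmd s+\rmd B$ from $X_t=h$ until time $\bar q$. The drift is Lipschitz, and along $X$,
\begin{equation}\label{eq:ito}
\rmd f'=f''\rmd B,\qquad\rmd f''=-mf''^2\rmd s+f'''\rmd B,\qquad\rmd f'''=-3mf''f'''\rmd s+f''''\rmd B.
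\end{equation}
So $f'''\exp(3\int mf'')$ is a martingale with nonnegative terminal value, and $f'''(t,h)\ge0$. The function $\psi$ solves the backward heat equation and $\psi'\ge-1$. Hence $\psi-D_\zeta f'$ has drift $mf'(1+\psi')\ge0$. Its terminal value is nonpositive, and therefore so is its initial value.
\end{proof}

\subsection{Finiteness and continuity}
The map $D\mapsto\cE_K(D)$ is nonincreasing, and $\cE_K(cD)=\cE_K(D)/c$. Since $D(0)(1-t)\le D(t)\le D(0)$, Lemma~\ref{lem:control} gives, for all $D\in\cD$,
\begin{equation}\label{eq:size}
\frac{c_K}{D(0)}\le\cE_K(D)\le\frac{C_K}{D(0)},\qquad c_K=\E(K-Z)_+^2,\quad C_K=-2\E\log\cN(K).
\end{equation}
Write $\Psi(\alpha,K)$ and $\alpha_c[K]$ for the infima in~\eqref{eq:phi} and~\eqref{eq:alphac} with $K$ in place of $K_x$. Then $1/C_K\le\alpha_c[K]\le1/c_K$ and $\Psi\le0$.

\begin{lemma}\label{lem:threshold}
We have $\Psi(\alpha,K)>-\infty$ if and only if $\alpha<\alpha_c[K]$. The functions $\alpha_c(x)$ and $\phi(x)\in[-\infty,0]$ are jointly continuous in $(\alpha,\kappa,x)\in(0,\infty)\times\R\times[-1,1]$.
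\end{lemma}
\begin{proof}
\emph{Suppose $\alpha\ge\alpha_c[K]$.} By~\eqref{eq:size} there are $D_j\in\cD$ with $D_j(0)=1$, $D_j(1)>0$ and $\int1/D_j-\alpha\cE_K(D_j)\le1/j$. For $c\in(0,1)$, the function $D=\min(cD_j,1-t)$ lies in $\cD_1$. It switches from $cD_j$ to $1-t$ at a single time $t_c\ge1-c$. Hence
\[
2\cH(D)-\alpha\cE_K(D)\le\frac1c\int_0^{t_c}\frac{\rmd t}{D_j}+\log(1-t_c)-\frac\alpha c\cE_K(D_j)\le\frac1{cj}+\log c .
\]
Letting $j\to\infty$ and then $c\to0$ gives $\Psi=-\infty$.

\emph{Suppose $\alpha<\alpha_c[K]$.} We claim that for each $\eps>0$ there is $\tau\in(0,1)$ such that
\begin{equation}\label{eq:lift}
\cE_K(D)\le(1+\eps)\,\cE_K(D+\tau D(0))\qquad\text{for all }D\in\cD.
\end{equation}
Normalize $D(0)=1$, so that $D\ge1-t$. Take $\rho\in(0,1)$ and $L>0$, and let $W_s=(B_{1-\rho+\rho s}-B_{1-\rho})/\sqrt\rho$. Apply Lemma~\ref{lem:control} in the filtration of $W$, with $\zeta=\delta_0$ and constant margin $-L$. It gives a functional $\eta$ of $W$ with $W_1+\eta\ge-L$ and $\|\eta\|_{1-s}\le\delta_L$, where $\delta_L\to0$ as $L\to\infty$.

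If $B_1+\xi\ge K$, then $B_{1-\rho}+\xi_{1-\rho}\ge K$. So $\xi'=\xi_{1-\rho}+\sqrt\rho(L+\eta)$ also satisfies $B_1+\xi'\ge K$. Splitting $\eta$ into its mean and its centered part, we get
\[
\|\xi'\|_D\le\sqrt{1+\tau/\rho}\,\|\xi\|_{D+\tau}+\sqrt\rho\,(L+\delta_L)+\delta_L .
\]
Also $\|\xi\|_{D+\tau}^2\ge c_K/2$. Choosing $L$, then $\rho$, then $\tau$ proves~\eqref{eq:lift}.

For $D\in\cD_1$ and $c=\tau D(0)$, it follows that
\[
\frac{\alpha_c[K]}{1+\eps}\,\cE_K(D)\le\int_0^1\frac{\rmd t}{c+D}=2\cH_c(D)+\log\frac{1+c}c\le2\cH(D)+\log\frac2{\tau D(0)} .
\]
For small $\eps$, \eqref{eq:size} now gives $2\cH(D)-\alpha\cE_K(D)\ge c'/D(0)-\log(2/(\tau D(0)))$ with $c'>0$. This is bounded below.

\emph{Continuity.} Replacing $\xi$ by $\xi+K'-K$ shows that $|\cE_{K'}^{1/2}-\cE_K^{1/2}|\le\|K'-K\|_{L^2}/\sqrt{D(0)}$. By~\eqref{eq:size}, $\cE_{K'}/\cE_K\to1$ uniformly on $\cD$ as $K'\to K$. So $\alpha_c[\cdot]$ is continuous, and $\Psi(\alpha,K')$ lies between the two values $\Psi((1\pm o(1))\alpha,K)$. As an infimum of affine functions, $\Psi(\cdot,K)$ is concave and upper semicontinuous. It is therefore continuous on $(0,\alpha_c[K])$ and tends to $-\infty$ at $\alpha_c[K]$. Continuity at $x=\pm1$ follows from $\phi\le\frac12\log(1-x^2)$ and from $c_{K_x}\to\infty$, which holds because $S$ has full support.
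\end{proof}

\section{Computing the expected log-partition function}\label{app:parisi}
\begin{theorem}\label{thm:parisi}
Let $U$ be regular. Let $g_i\sim N(0,I_N)$ and copies $K_i$ of $K$ be independent. If $n/N\to\alpha$, then
\[
F_N:=\frac1N\E\log\int\exp\Big(\sum_{i\le n}U(g_i\cdot\sigma-K_i)\Big)\rmd\omega_N(\sigma)\longrightarrow\inf_{\zeta\in\cP}\{\cH(D_\zeta)+\alpha\cV_U(\zeta)\}.
\]
\end{theorem}
Since $U$ is bounded, we may take $n$ to be Poisson with mean $\alpha N$. Brackets $\langle\cdot\rangle$ denote Gibbs averages over independent replicas, and $R_{ij}=\sigma^i\cdot\sigma^j$.

\subsection{Preliminaries}
Let $\zeta\in\cP$ have atoms $q_0<\dots<q_k$, and put $m_l=\zeta([0,q_l))$ and $m_{k+1}=1$. Let $(v_\gamma)_{\gamma\in\mathbb N^k}$ be the Ruelle cascade with parameters $m_1,\dots,m_k$. Write $\gamma\wedge\gamma'$ for the depth of the last common ancestor. We use two standard facts.

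\textbf{(C)} (\cite[Theorems 2.9 and 4.4]{Pan}, \cite[Section 2.2]{OAI}.) Place independent marks on the vertices of the tree, identically distributed within each level. Let $X_\gamma$ be a fixed function of the marks on the path to $\gamma$, with $\E(|X_\gamma|+e^{X_\gamma})<\infty$. Given the root mark, the mean of $\log\sum_\gamma v_\gamma e^{X_\gamma}$ is obtained by applying $X\mapsto m_l^{-1}\log\E_le^{m_lX}$ for $l=k,\dots,1$, where $\E_l$ integrates the mark at level $l$. Its conditional variance is bounded in terms of $(m_l)$ alone. Two samples from the weights proportional to $v_\gamma e^{X_\gamma}$ satisfy $\E\langle\one\{\gamma^1\wedge\gamma^2\ge l\}\rangle=1-m_l$.

\textbf{(G)} (\cite[Section 2.4]{Pan}.) A sequence of random probability measures on unit spheres satisfies the \emph{Ghirlanda--Guerra (GG) identities} if, for all $p\ge1$, $r\ge2$ and all bounded continuous functions $\Theta$ of $(R_{ij})_{i,j\le r}$,
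\[
r\,\E\langle\Theta R_{1,r+1}^p\rangle-\E\langle\Theta\rangle\,\E\langle R_{12}^p\rangle-\sum_{j=2}^r\E\langle\Theta R_{1j}^p\rangle\to0 .
\]
In that case every subsequential limit in law of $(R_{ij})_{i\ne j}$ has $R_{12}\ge0$, and its law $\Pi_\zeta$ depends only on the law $\zeta$ of $R_{12}$. The map $\zeta\mapsto\Pi_\zeta$ is defined and weakly continuous on all probability measures on $[0,1]$. For $\zeta\in\cP$, it is the law of $(q_{\gamma^i\wedge\gamma^j})_{i\ne j}$ under the cascade.

\begin{lemma}\label{lem:cavity}
Let $U$ be continuous with $-C(1+z^2)\le U(z)\le C$. Then $\cV_U$ extends continuously to all probability measures on $[0,1]$. If the GG identities hold and the law of $R_{12}$ tends to $\zeta$, then for $j$ independent new constraints
\[
\E\log\Big\langle\prod_{i\le j}e^{U(g_i\cdot\sigma-K_i)}\Big\rangle\to j\,\cV_U(\zeta).
\]
\end{lemma}
\begin{proof}
The Gibbs average $T$ inside the logarithm is bounded, and $\E\log^2T\le C'$ by Jensen's inequality. Each moment of $T$ is the expectation of a bounded continuous function of finitely many overlaps. So $\E\log T$ converges to a limit determined by $\Pi_\zeta$. The same reasoning, with the same functions, applies to
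\[
\sum_\gamma v_\gamma\prod_{i\le j}\E_Z\exp U\big(z_{i,\gamma}+\sqrt{1-q_k}\,Z-K_i\big)
\]
along any sequence in $\cP$ tending to $\zeta$. Here the $z_i$ are independent Gaussian fields with covariance $q_{\gamma\wedge\gamma'}$. By (C), the expected logarithm of this sum is $j\cV_U$.
\end{proof}

To obtain the GG identities we add to the Hamiltonian the perturbation
\[
N^{3/8}\sum_{p\le N}2^{-p}\tau_pY_p(\sigma),\qquad\tau\in[0,3]^N,
\]
where the $Y_p$ are independent centered Gaussian fields with covariance $R_{12}^p$. Let $\Lambda(\tau)$ be the log-partition function and $\bar\Lambda=\E\Lambda$. Gaussian integration by parts gives
\begin{equation}\label{eq:pert}
0\le\partial_{\tau_p}\bar\Lambda\le2N^{3/4}4^{-p}\tau_p,
\end{equation}
so the perturbation changes $\bar\Lambda$ by $o(N)$. Let $\tau^\pm$ be $\tau$ with $\tau_p$ shifted by $\pm N^{-1/8}$, and put $\Delta_p=\bar\Lambda(\tau^+)+\bar\Lambda(\tau^-)-2\bar\Lambda(\tau)\ge0$.

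\begin{lemma}\label{lem:GG}
Suppose $\E|\Lambda-\bar\Lambda|\le C\sqrt N$ on $[0,3]^N$. Consider a sequence $\tau\in[1,2]^N$ along which $\Delta_p=o(N^{5/8})$ for each $p$. Then the GG identities hold.
\end{lemma}
\begin{proof}
Let $T=N^{1/4}2^{-p}Y_p$ and $c=\frac12(\bar\Lambda(\tau^+)-\bar\Lambda(\tau^-))$. By Jensen's inequality,
\[
\langle|T-c|\rangle\le\log\langle e^{T-c}+e^{c-T}\rangle\le\log2+\max_\pm\{\Lambda(\tau^\pm)-\Lambda(\tau)\mp c\}.
\]
The right side has mean at most $\Delta_p/2+O(\sqrt N)$. Hence $\E\langle|Y_p-\E\langle Y_p\rangle|\rangle=o(N^{3/8})$. By Gaussian integration by parts, $\E\langle\Theta\rangle\E\langle Y_p\rangle-\E\langle\Theta Y_p(\sigma^1)\rangle$ equals $N^{3/8}2^{-p}\tau_p$ times the expression in (G).
\end{proof}

The concentration hypothesis holds for the perturbed model. Adding a constraint changes $\Lambda$ by at most $\|U\|_\infty$, and $\Lambda$ is $O(N^{3/8})$-Lipschitz in the Gaussian coefficients of the $Y_p$. The Poisson and Gaussian Poincar\'e inequalities then bound its variance by $O(N)$.

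\subsection{Lower bound}
\textbf{Slicing.} For $\eps\in(0,1)$ let $U_\eps(z)=-\frac12\log\eps-\frac{1-\eps}{2\eps}z^2$. Let $g\sim N(0,I_N)$, and let $\omega_{g^\perp}$ be the uniform measure on the unit sphere of $g^\perp$. We claim that, uniformly over continuous $H$,
\begin{equation}\label{eq:slice}
\E_g\log\int e^H\rmd\omega_{g^\perp}\le\E_g\log\int e^{H(\sigma)+U_\eps(g\cdot\sigma)}\rmd\omega_N+o(1).
\end{equation}
Let $\mathfrak n_\eta$ be the density of $N(0,\eta)$. Under $\omega_N$, the coordinate $\sigma_1$ has density $c_N(1-t^2)^{(N-3)/2}$ with $c_N\sim\sqrt{N/2\pi}$. Therefore
\[
T(g):=\frac{c_N}{\|g\|}\int e^H\rmd\omega_{g^\perp}=\lim_{\eta\to0}\int e^H\mathfrak n_\eta(g\cdot\sigma)\,\rmd\omega_N .
\]
Write $g=\sqrt{1-\eps}\,g'+\sqrt\eps\,g''$ with independent standard Gaussian vectors. By Fatou's lemma,
\[
\E_{g''}T(g)\le\int e^H\mathfrak n_\eps(\sqrt{1-\eps}\,g'\cdot\sigma)\,\rmd\omega_N=\frac1{\sqrt{2\pi}}\int e^{H+U_\eps(g'\cdot\sigma)}\rmd\omega_N.
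\]
Jensen's inequality in $g''$ and $\E\log(\|g\|/c_N)\to\log\sqrt{2\pi}$ give~\eqref{eq:slice}.

Put $c=\eps/(1-\eps)$. The solution of~\eqref{eq:rec} with terminal value $U_\eps$ is
\[
f(t,h)=-\frac{h^2}{2(c+D_\zeta(t))}-\frac12\int_t^1\frac{\rmd s}{c+D_\zeta(s)}-\frac12\log\eps .
\]
So, with margin $K=0$, we have $\cV_{U_\eps}(\zeta)=-\cH_c(D_\zeta)$. By continuity this holds for every $\zeta$.

\textbf{Increments.} Let $\bar\Lambda_N(\tau)$ refer to the perturbed model in dimension $N$. Let $\langle\cdot\rangle$ refer to the same model with a Poisson$(\alpha(N-1))$ number of constraints. Its restriction to $g^\perp$ is the model in dimension $N-1$, except for the strength and the last term of the perturbation. By~\eqref{eq:pert} these differences contribute $o(1)$. Thus~\eqref{eq:slice} gives, uniformly in $\tau$,
\[
\bar\Lambda_N(\tau)-\bar\Lambda_{N-1}(\tau)+o(1)\ge J_N(\tau):=\E\log\Big\langle\prod_{i\le\pi}e^{U(g_i\cdot\sigma-K_i)}\Big\rangle-\E\log\langle e^{U_\eps(g\cdot\sigma)}\rangle,
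\]
where $\pi$ is Poisson$(\alpha)$ and the constraints are new. Note that $|J_N|\le C_\eps$.

Average over uniform $\tau\in[1,2]^N$ and telescope. This gives $\liminf F_N\ge\liminf\E_\tau J_N$. Integrating~\eqref{eq:pert} shows $\E_\tau\Delta_p\le6\cdot4^{-p}\sqrt N$ for the model $\langle\cdot\rangle$. By Markov's inequality we can choose $\tau$ with $\sum_p\Delta_p\le N^{9/16}$ and $J_N(\tau)\le\E_\tau J_N+o(1)$. Lemmas~\ref{lem:GG} and~\ref{lem:cavity} then give a measure $\zeta_c$ with
\[
\liminf F_N\ge\alpha\cV_U(\zeta_c)+\cH_c(D_{\zeta_c}).
\]
Let $\zeta$ be a limit point of $\zeta_c$ as $c\downarrow0$. Each $\cH_c$ is continuous in $\zeta$ and $\cH_c\uparrow\cH$, so $\liminf F_N\ge\alpha\cV_U(\zeta)+\cH(D_\zeta)$. Finally, round $\zeta$ down to a fine grid in $[0,1)$. This increases $D_\zeta$, hence decreases $\cH$, and it changes $\cV_U$ arbitrarily little. The lower bound follows.

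\subsection{Upper bound}
Fix $\zeta\in\cP$ and its cascade. Put $D_l=D_\zeta(q_l)$ and $r_l=1-\int_{[q_l,1)}q\,\rmd\zeta$. Then $r_0=D_0$, and for $l\ge1$,
\begin{equation}\label{eq:rl}
r_l=D_l+m_lq_l=D_{l-1}+m_lq_{l-1}.
\end{equation}
Place independent $N(0,I_N)$ vectors $z_{\gamma|l}$ on the vertices. For $h\in[0,\infty)^{k+1}$ let $z^h_\gamma=\sum_{l=0}^k\sqrt{h_l}\,z_{\gamma|l}$. Define
\[
\Lambda(t,h,\tau)=\log\sum_\gamma v_\gamma\int\exp\big(H_{t,\tau}(\sigma)+\sqrt{N-3}\,z^h_\gamma\cdot\sigma\big)\rmd\omega_N,
\]
where $H_{t,\tau}$ is the perturbed Hamiltonian with a Poisson$(tN)$ number of constraints. For bounded $(t,h)$ the concentration hypothesis of Lemma~\ref{lem:GG} still holds. Indeed, by (C) the variance given $H_{t,\tau}$ and the root vector is $O(1)$, and the Poincar\'e inequalities apply to the conditional mean.

\textbf{The bound at $t=0$.} Let $\chi(b)=b-1-\log b\ge0$. From the density of $\sigma_1$ and the inequality $\log(1-s^2)\le b(1-s^2)-1-\log b$, we get for all $b>0$
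\[
\int e^{\sqrt{N-3}\,z\cdot\sigma}\rmd\omega_N\le2c_N\exp\Big(\frac{\|z\|^2}{2b}+\frac N2\chi(b)\Big).
\]
Take $b=b_k$, where $b_0=1/D_0$ and $b_l=b_{l-1}+m_lh_l$. The recursion in (C) is monotone, and on this quadratic bound it consists of Gaussian integrals. It gives, uniformly in $h$,
\[
\frac2N\bar\Lambda(0,h,0)\le\chi(b_k)+\frac{h_0}{b_0}+\sum_{l=1}^k\frac1{m_l}\log\frac{b_l}{b_{l-1}}+o(1).
\]
On the other hand, by~\eqref{eq:rl} and direct integration,
\begin{align*}
\sum_{l=0}^kr_lh_l&=D_0h_0+\sum_{l=1}^k\frac{b_lD_l-b_{l-1}D_{l-1}}{m_l}+b_kq_k-b_0q_0,\\
2\cH(D_\zeta)&=\frac{q_0}{D_0}+\sum_{l=1}^k\frac1{m_l}\log\frac{D_{l-1}}{D_l}+\log D_k .
\end{align*}
Subtracting both lines leaves $-\sum_{l=1}^k(m_l^{-1}-m_{l+1}^{-1})\chi(b_lD_l)\le0$. Hence
\begin{equation}\label{eq:initial}
\frac1N\bar\Lambda(0,h,0)-\frac12\sum_lr_lh_l\le\cH(D_\zeta)+o(1).
\end{equation}
Apply this with all atoms shifted by a small $\delta>0$, which replaces $r_l$ by $r_l-\delta(1-m_l)$. We see that the left side of~\eqref{eq:initial} is also at most $C-c\sum_lh_l$, with $C,c>0$ independent of $N$.

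\textbf{The contact point.} Fix $\eta>0$, and for $t\in[0,\alpha]$ consider
\[
\cG(t,h,\tau)=\frac{\bar\Lambda(t,h,\tau)}N-\frac12\sum_lr_lh_l-t(\cV_U(\zeta)+\eta)-4N^{-1/4}\sum_{p\le N}4^{-p}(\tau_p-1)^2 .
\]
By the last bound, $\cG$ attains its maximum at a point where $h$ is bounded uniformly in $N$. By~\eqref{eq:pert}, $\tau\in[1,2]^N$ there, and maximality gives $\Delta_p\le8\sqrt N$. So the GG identities hold at the maximizers.

Suppose that along a subsequence the maximizers have $t>0$ and the law of $R_{12}$ tends to $\zeta'$. We have $N^{-1}\partial_t\bar\Lambda=\E\log\langle e^{U(g\cdot\sigma-K)}\rangle$. So $\partial_t\cG\ge0$ and Lemma~\ref{lem:cavity} give
\begin{equation}\label{eq:contra}
\cV_U(\zeta')\ge\cV_U(\zeta)+\eta .
\end{equation}
Next, $\partial_{h_l}\bar\Lambda=\frac{N-3}2(1-\E\langle R_{12}\one\{\gamma^1\wedge\gamma^2\ge l\}\rangle)$, and $\partial_{h_l}\cG\le0$. Given $s<q_k$, let $l$ be the least index with $q_l>s$. Using (C),
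\[
\E\langle(R_{12}-s)_+\rangle\ge\E\langle(R_{12}-s)\one\{\gamma^1\wedge\gamma^2\ge l\}\rangle\ge1-r_l-s(1-m_l)-o(1).
\]
The right side is $\int(q-s)_+\rmd\zeta-o(1)$, so $D_{\zeta'}\le D_\zeta$. Take $\zeta_j\in\cP$ tending to $\zeta'$. The functions $\min(D_{\zeta_j},D_\zeta)$ lie in $\cD_1$ and tend to $D_{\zeta'}$. Formula~\eqref{eq:control} is nondecreasing in $D$, so $\cV_U(\zeta')\le\cV_U(\zeta)$. This contradicts~\eqref{eq:contra}.

So for large $N$ the maximum is attained at $t=0$. Comparing with $t=\alpha$, $h=0$ and using~\eqref{eq:initial}, we get $F_N\le\cH(D_\zeta)+\alpha(\cV_U(\zeta)+\eta)+o(1)$. This proves Theorem~\ref{thm:parisi}.\qed

\section{Hard constraints: proof of Theorem~\ref{thm:main}}\label{app:hard}
For a suitable constant $C_0$, the event $\Omega=\{\|M\|_{\rm op}\le C_0\sqrt d\}$ holds w.o.p.

\subsection{Proof of Proposition~\ref{prop:soft}}
First let $u$ be regular. On $\Omega$, the function $\sum_iu(M_i\cdot\theta)$ is $Cd$-Lipschitz in $\theta$. So the functions
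\[
x\mapsto\frac1d\log\int\exp\Big(\sum_iu\big(xs_i+\sqrt{1-x^2}\,g_i\cdot\sigma\big)\Big)\rmd\omega_{d-1}(\sigma)
\]
are equicontinuous on $[-1,1]$. At fixed $x\in(-1,1)$, this quantity is w.o.p.\ within $\eps$ of $\phi_u(x)-\frac12\log(1-x^2)$. This follows from Theorem~\ref{thm:parisi}, \eqref{eq:control} and the bounded differences inequality. Hence the limit is uniformly continuous, and by a finite net the approximation is uniform in $x$. Integrating against the density $c_d(1-x^2)^{(d-3)/2}$ of $\theta_1$ proves the claim.

For $L$-Lipschitz $u$, truncation and mollification give a regular $L$-Lipschitz $\tilde u$ with $|u(z)-\tilde u(z)|\le\eps(1+z^2)$. On $\Omega$, the two Hamiltonians differ by at most $C\eps d$. In the definition of $\phi_u$, only $\xi$ with $\|\xi\|_{L^2}\le\|\xi\|_D\le2L$ can improve on $\xi=0$. So $|\phi_u-\phi_{\tilde u}|\le C\eps$.\qed

\subsection{Upper bound on the volume}
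Lemma~\ref{lem:threshold} gives the assertions of Theorem~\ref{thm:main} on continuity and finiteness. Let $u_\beta=-\beta\ell(\cdot-\kappa)$, so that $\omega_d(S_\kappa(I))\le Z_{u_\beta}(I)$. By Lemma~\ref{lem:control} and an exchange of two infima, $\phi_{u_\beta}\downarrow\phi$ pointwise. These functions are continuous on the compact set $\bar I$, so $\sup_I\phi_{u_\beta}\downarrow\sup_I\phi$. Proposition~\ref{prop:soft} now gives (b) and the upper bound in (a).

\subsection{Lower bound on the volume}
We need two lemmas. The first repairs small violations.

\begin{lemma}\label{lem:repair}
There is $\tau=\tau(\alpha)>0$ such that the following holds w.o.p. If $0<\delta\le\tau\eta$ and $b\in\R^n$ satisfies $\sum_i(b_i+\eta)_+^2\le\delta^2d$, then there is $v_0$ with $\|v_0\|\le2\delta$ and $Mv_0\ge b$ coordinatewise.
\end{lemma}
\begin{proof}
Let $Y=\{z\in\mathbb S^{n-1}:\|z\|_1\le\tau\sqrt d\}$ and $g\sim N(0,I_n)$. Splitting the coordinates of $g$ at level $L$ gives
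\[
\E\max_{z\in Y}g\cdot z\le L\tau\sqrt d+\big(n\,\E(|Z|-L)_+^2\big)^{1/2}\le\sqrt d/4,
\]
for $L$ large and then $\tau$ small. Gordon's inequality~\cite{Gor} states that $\E\min_Y\|\sum_iz_ig_i\|\ge\E\|g_1\|-\E\max_Yg\cdot z$. By Gaussian concentration, w.o.p.\ $\|M^\top z\|\ge\sqrt d/2$ on $Y$.

For $z\ge0$ we have $z\cdot b\le\delta\sqrt d\|z\|_2-\eta\|z\|_1$. If this is positive, then $z/\|z\|_2\in Y$. In all cases, therefore, $z\cdot b\le2\delta\|M^\top z\|$. By the minimax theorem, with $z$ ranging over the simplex,
\[
\max_{\|v\|\le2\delta}\min_i\,(M_i\cdot v-b_i)=\min_z\,\{2\delta\|M^\top z\|-z\cdot b\}\ge0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:body}
Let $v\sim N(0,r^2I_d/d)$ and $Q=\{v:\|v\|\le2r,\ \max_i|M_i\cdot v|\le\eta\}$. Given $\eps,\eta>0$, for small $r$ and large $d$ we have, for every $M\in\Omega$ and $v_0\in\R^d$,
\[
\P_v(v\in v_0+Q)\ge\exp\big(-\eps d-d\|v_0\|^2/2r^2\big).
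\]
\end{lemma}
\begin{proof}
Symmetric convex sets are positively correlated under a centered Gaussian measure~\cite{Roy}; the case of slabs goes back to Khatri and \v Sid\'ak. Since $\|M_i\|\le C_0\sqrt d$, this gives $\P_v(Q)\ge\frac34(1-2\cN(\eta/C_0r))^n\ge e^{-\eps d}$. As $Q$ is symmetric, $\P_v(v_0+Q)\ge e^{-d\|v_0\|^2/2r^2}\P_v(Q)$.
\end{proof}

Choose $x$ in the interior of $I$ with $\phi(x)\ge\sup_I\phi-\eps$, and a compact interval $J\ni x$ inside the interior of $I$. By Lemma~\ref{lem:threshold}, there is $\eta>0$ such that raising the margin to $\kappa+4\eta$ lowers $\phi(x)$ by at most $\eps$. Put
\[
e_i(\theta)=(\kappa+3\eta-M_i\cdot\theta)_+,\qquad T_\delta=\Big\{\theta\in\mathbb S^{d-1}:\ \theta_1\in J,\ \sum_ie_i(\theta)^2\le\delta^2d\Big\}.
\]

\textbf{Step 1: many points have small violations.} We show that for every $\delta>0$, w.o.p.
\begin{equation}\label{eq:T}
\omega_d(T_\delta)\ge\tfrac12e^{d(\phi(x)-2\eps)} .
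\end{equation}
Let $\ell_i=\ell(M_i\cdot\theta-\kappa-4\eta)$. Let $Z_\beta$ and $\langle\cdot\rangle$ be the partition function and Gibbs average for the weight $e^{-\beta\sum_i\ell_i}$ on $\{\theta_1\in J\}$. Proposition~\ref{prop:soft} gives $Z_\beta\ge e^{d(\phi(x)-2\eps)}$ w.o.p., and always $Z_\beta\ge e^{-C_\beta d}$. By Jensen's inequality, for large $d$,
\[
\beta\,\E\Big\langle\sum_i\ell_i\Big\rangle\le\E\log\big\langle e^{\beta\sum_i\ell_i}\big\rangle\le-\E\log Z_\beta\le Cd,
\]
with $C$ independent of $\beta$.

Let $\langle\cdot\rangle_i$ omit the $i$-th factor, so that it is independent of $M_i$. As functions of $M_i\cdot\theta$, the quantity $e_i^4$ is nonincreasing and $e^{-\beta\ell_i}$ is nondecreasing. Chebyshev's association inequality gives $\E\langle e_i^4\rangle\le\E\langle e_i^4\rangle_i\le C$. Also, $e_i>0$ implies $\ell_i\ge\ell(-\eta)>0$. By Cauchy--Schwarz,
\[
\E\Big\langle\sum_ie_i^2\Big\rangle\le Cd/\sqrt\beta .
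\]
Fix $\beta$ large. With probability at least $3/4$, the Gibbs measure of $T_{\delta/2}$ is at least $1/2$, and then $\omega_d(T_{\delta/2})\ge Z_\beta/2$. So the set $E$ of matrices for which $T_{\delta/2}$ satisfies the bound~\eqref{eq:T} has probability at least $1/2$.

The function $w$ is log-concave, so the law of $M$ is $1$-strongly log-concave. Therefore $\P(\operatorname{dist}(M,E)\ge t)\le e^{-t^2/4}/\P(E)$ for the Frobenius distance~\cite[Theorem 3.1.4]{Tal}. Thus w.o.p.\ $M$ is within $\delta\sqrt d/2$ of some $M'\in E$. Then $T_\delta(M)\supseteq T_{\delta/2}(M')$, which proves~\eqref{eq:T}.

\textbf{Step 2: repair.} Choose $r<1/6$ so small that Lemma~\ref{lem:body} applies, $3r|\kappa|\le\eta$, and the $6r$-neighborhood of $J$ lies in $I$. Then choose $\delta\le\min(\tau\eta,r/2)$ with $2\delta^2/r^2\le\eps$.

For $\theta\in T_\delta$, apply Lemma~\ref{lem:repair} with $b_i=\kappa+2\eta-M_i\cdot\theta$ to obtain $v_0$. Every $v\in v_0+Q$ satisfies $\|v\|\le3r$ and
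\[
M_i\cdot(\theta+v)\ge\kappa+\eta\ge\kappa\|\theta+v\|\qquad\text{for all }i.
\]
So $\theta'=(\theta+v)/\|\theta+v\|$ lies in $S_\kappa(I)$. For Gaussian $v$, the Markov kernel $\theta\mapsto\theta'$ preserves $\omega_d$ by rotational invariance. Lemma~\ref{lem:body} then gives
\[
\omega_d(S_\kappa(I))\ge\int_{T_\delta}\P_v(\theta'\in S_\kappa(I))\,\rmd\omega_d(\theta)\ge e^{-2\eps d}\omega_d(T_\delta).
\]
Together with~\eqref{eq:T}, this completes the proof of (a).

\subsection{Absence of interpolators}
Suppose $\alpha>\sup_I\alpha_c$. By Lemma~\ref{lem:threshold}, for small $\eta$ this remains true at margin $\kappa-2\eta$ on the $\eta$-neighborhood $I'$ of $I$ in $[-1,1]$. Assume that $\Omega$ holds and that some $\theta\in S_\kappa(I)$ exists. For small $r$, the set $\theta+Q$ lies in the ball of radius $2$ and in the cone over $S_{\kappa-2\eta}(I')$. By Lemma~\ref{lem:body}, its volume is at least $e^{-d}(2\pi r^2/d)^{d/2}$, while the ball has volume at most $(8\pi e/d)^{d/2}$. Hence $\omega_d(S_{\kappa-2\eta}(I'))\ge e^{-Cd}$. By (b), this fails w.o.p., which proves (c).\qed

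\section{Uniqueness of the typical overlap: proof of Theorem~\ref{thm:unique}}\label{app:unique}
Let $\nu$ be the image of $\zeta\in\cP$ under $q\mapsto x^2+(1-x^2)q$, and let $f_\nu$ be the hard wall solution of~\eqref{eq:rec} for $\nu$. Brownian scaling gives $f_\zeta(0,-K_x)=f_\nu(x^2,xS-\kappa)$. Also $D_\nu(x^2+(1-x^2)t)=(1-x^2)D_\zeta(t)$. By Lemma~\ref{lem:control},
\begin{equation}\label{eq:P}
\phi(x)=\inf_{\nu\in\cP,\ \operatorname{supp}\nu\subset[x^2,1)}P_\nu(x),\qquad P_\nu(x)=\cH(D_\nu)-\frac{x^2}{2D_\nu(0)}+\alpha\E f_\nu(x^2,xS-\kappa).
\end{equation}

\textbf{Step 1: the support can be kept away from $x^2$.} For $a\in[x^2,1)$ let $\nu^a$ be the image of $\nu$ under $q\mapsto\max(q,a)$. Write $D,m,f$ for the objects attached to $\nu$. For $b$ close to $1$,
\[
P_{\nu^a}(x)=\frac{a-x^2}{2D(a)}+\frac12\int_a^b\frac{\rmd t}{D}+\frac12\log(1-b)+\alpha\E f\big(a,xS-\kappa+\sqrt{a-x^2}\,Z\big).
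\]
Away from the atoms of $\nu$, the Parisi equation gives
\[
\frac{\rmd}{\rmd a}P_{\nu^a}(x)=\frac{m(a)}2\Big(\frac{a-x^2}{D(a)^2}-\alpha\E f'^2\Big).
\]
By Lemma~\ref{lem:shape}, $D(a)\E f'\ge\E(\kappa-xS-\sqrt{1-x^2}Z)_+$. The right side is continuous and positive on $[-1,1]$. So there is $c_0>0$, independent of $x$ and $\nu$, such that
\begin{equation}\label{eq:gap}
P_{\nu^a}(x)\le P_\nu(x)\qquad\text{whenever }a\le x^2+c_0 .
\end{equation}

\textbf{Step 2: derivatives in $x$.} Let $\nu$ be supported in $[a,1)$ and let $x^2<a$. Then $f$ solves the backward heat equation on $[0,a]$. Write $\E f(x^2,xS-\kappa)=\E[w(G)f(x^2,xG-\kappa)]$. Each $x$-derivative, followed by integration by parts in $G$, differentiates both $w$ and $f$ once:
\begin{align*}
P_\nu'(x)&=-\frac x{D(0)}+\alpha\E\big[w'(G)f'(x^2,xG-\kappa)\big],\\
P_\nu''(x)&=-\frac1{D(0)}+\alpha\E\big[w''(G)f''(x^2,xG-\kappa)\big].
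\end{align*}
For the mixture, the last expectation is nonpositive because $w''>0$ and $f''\le0$. For the logistic model, $w''$ is odd and negative on $(0,\infty)$, and the expectation equals
\[
\E\Big[w''(G)\big(f''(x^2,xG-\kappa)-f''(x^2,-xG-\kappa)\big)\one\{G>0\}\Big].
\]
This is nonpositive for $x\ge0$ because $f'''\ge0$.

In both models $w'>0$. So there is $c_1\in(0,1)$ with $\alpha\E[w'(G)\psi(x^2,xG-\kappa)]\ge c_1$ on $[-1,1]$. Using Lemma~\ref{lem:shape} and $D(x^2)=D(0)\le1$, we conclude that
\begin{equation}\label{eq:der}
P_\nu''(x)\le-1\quad(x\ge0),\qquad\qquad P_\nu'(x)\ge c_1-x\quad(x\le c_1).
\end{equation}

\textbf{Step 3: conclusion.} For $b<1$ and $x^2<b$, let $\phi^b(x)$ be the infimum in~\eqref{eq:P} over $\nu$ supported in $[x^2,b]$. It is finite by~\eqref{eq:size}. Given $x_0$ with $x_0^2<b$, choose $a$ with $x_0^2<a<\min(b,x_0^2+c_0)$. By~\eqref{eq:gap}, near $x_0$ the function $\phi^b$ is the infimum of $P_\nu$ over the fixed family of measures supported in $[a,b]$. By~\eqref{eq:der}, the following properties hold locally for $\phi^b$:
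\begin{equation}\label{eq:shape}
\phi(x)+\tfrac12x^2\text{ is concave on }(0,1),\qquad\phi(x)+\tfrac12(x-c_1)^2\text{ is nondecreasing on }(-1,c_1].
\end{equation}
Since $\phi^b$ is finite, they hold on all of its domain. They pass to the decreasing limit $\phi$ as $b\uparrow1$.

If $\alpha<\alpha_\star$, the continuous function $\phi$ has a finite maximum. By~\eqref{eq:shape}, the maximizer $x_\star$ is unique, $x_\star\ge c_1$, and $\phi(x)\le\phi(x_\star)-\frac12(x-x_\star)^2$ for $x\ge c_1$. For $x\le c_1$,
\[
\phi(x)\le\phi(x_\star)-\tfrac12(x_\star-c_1)^2-\tfrac12(c_1-x)^2\le\phi(x_\star)-\tfrac14(x-x_\star)^2 .
\]
This proves the theorem.\qed

The map $\nu\mapsto\nu^a$ preserves point masses. So the same proof gives~\eqref{eq:shape} for $\phi_{\RS}$.

\section{Validity of the RS formula: proof of Theorem~\ref{thm:RS}}\label{app:RS}
Fix $x$, write $K=K_x$, and recall $V$ from~\eqref{eq:Phi} and $c_K$ from~\eqref{eq:size}. We have $0\le-\log\cN(v)-v_+^2/2\le C+\log(1+v_+)$ and $\E(K-\sqrt qZ)_+^2=c_K+O(1-q)$. So as $q\to1$, $\Phi(x,q)$ tends to $+\infty$ if $\alpha c_K<1$ and to $-\infty$ otherwise. In the latter case $\phi(x)=\phi_{\RS}(x)=-\infty$.

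The computation in Step 1 of Appendix~\ref{app:unique} gives $\partial_q\Phi=\frac1{2(1-q)}\big(\frac q{1-q}-\alpha\E\cA(V)^2\big)$, which is negative at $q=0$. Thus, when $\alpha c_K<1$, the infimum over $q$ is attained at some $q\in(0,1)$ with
\begin{equation}\label{eq:stat}
\alpha\E\cA(V)^2=\frac q{1-q}.
\end{equation}

\subsection{A sufficient condition for replica symmetry}
\begin{lemma}\label{lem:RS}
If~\eqref{eq:stat} holds and $\alpha\E\cA'(V)\le1$, then $\phi(x)=\Phi(x,q)$.
\end{lemma}
\begin{proof}
Let $D,m,f$ correspond to $\zeta=\delta_q$ and the hard wall. Solve $\rmd X=mf'\rmd t+\rmd B$ on $[0,1)$ with $X_0=-K$. By~\eqref{eq:ito}, $a_t=f'(t,X_t)$ is a martingale. It\^o's formula and $f\le0$ give
\[
\E\int_0^tma^2=2\E f(t,X_t)-2\E f(0,-K)\le\cE_K(D).
\]
By~\eqref{eq:xi}, the variable $\xi=\int_0^1ma$ satisfies $\|\xi\|_D^2\le\cE_K(D)$. Moreover $\E[B_1+\xi-K\mid\mathcal F_t]=X_t+D(t)a_t\ge0$ by Lemma~\ref{lem:shape}. Hence $B_1+\xi\ge K$.

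Let $\Gamma=\Gamma_\xi$ and $\rho_t=-D(t)f''(t,X_t)\in[0,1]$. Then $\Gamma'(t)=\E\rho_t^2\le\E\rho_t$. By~\eqref{eq:ito}, $\E\rho_t=\E\cA'(V)$ for $t\le q$, and
\[
\frac{\rmd}{\rmd t}\E\rho_t=\frac{\E(\rho_t^2-\rho_t)}{1-t}\le0\qquad\text{for }t>q.
\]
So $\alpha\Gamma'\le1$ on $[0,1)$. Also $\xi_q=\sqrt{1-q}\,\cA(V)$ in law, so $\alpha\Gamma(q)=q$ by~\eqref{eq:stat}.

Now take any $\tilde D\in\cD_1$ and put $k=1/\tilde D-1/D$. This function is nondecreasing on $[0,q]$ and nonnegative on $[q,1)$. Therefore
\begin{align*}
\big(2\cH(\tilde D)-\alpha\|\xi\|_{\tilde D}^2\big)-\big(2\cH(D)-\alpha\|\xi\|_D^2\big)&=\int_0^1k\,(1-\alpha\Gamma')\,\rmd t-\alpha k(0)\Gamma(0)\\
&\ge k(0)\,(q-\alpha\Gamma(q))=0 .
\end{align*}
Since $\cE_K(\tilde D)\le\|\xi\|_{\tilde D}^2$ and $\|\xi\|_D^2\le\cE_K(D)$, the function $D$ attains the infimum in~\eqref{eq:phi}.
\end{proof}

\paragraph{Proof of (a).} We use a Cauchy--Schwarz step that also appears in~\cite[Appendix E.1]{CE}. Put $y=q/(1-q)$. Gaussian integration by parts and~\eqref{eq:stat} give
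\[
\E\cA'(V)=-\frac{\E[Z\cA(V)]}{\sqrt y}\le\frac{(\E Z_-^2)^{1/2}(\E\cA(V)^2)^{1/2}}{\sqrt y}=\frac1{\sqrt{2\alpha}} .
\]
So $\alpha\E\cA'(V)\le\sqrt{\alpha/2}\le1$, and Lemma~\ref{lem:RS} applies.

\paragraph{Proof of (b).} Let $\alpha<\alpha_{\RS}$. The function $\phi_{\RS}$ is upper semicontinuous, is finite exactly on a nonempty open set, and satisfies~\eqref{eq:shape}. So it has a unique maximizer $x_1>0$, and it is continuous at $x_1$.

Let $x\le0$ or $x>x_1$, with $\phi_{\RS}(x)$ finite, and let $q$ be a minimizer. The smooth function $\Phi(\cdot,q)$ touches $\phi_{\RS}$ from above at $x$. By monotonicity of $\phi_{\RS}$ on each side of $x_1$, we get $x\,\partial_x\Phi(x,q)\le0$. Now
\begin{equation}\label{eq:dK}
x(1-x^2)\,\partial_xK_x=K_x-\kappa\sqrt{1-x^2},
\end{equation}
so for $\kappa\ge0$,
\[
0\ge x(1-x^2)\,\partial_x\Phi\ge-x^2-\frac\alpha{\sqrt{1-q}}\E[K\cA(V)] .
\]
From $\cA'(V)=\cA(V)^2-V\cA(V)$, integration by parts in $Z$, and~\eqref{eq:stat}, we obtain
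\[
\alpha\E\cA'(V)=q-\alpha\sqrt{1-q}\,\E[K\cA(V)]\le q+(1-q)x^2\le1 .
\]
Lemma~\ref{lem:RS} gives $\phi(x)=\phi_{\RS}(x)$. By continuity this also holds at $x_1$. Since $\phi\le\phi_{\RS}$, it follows that $\alpha<\alpha_\star$ and $x_\star=x_1$. The inequality $\alpha_\star\le\alpha_{\RS}$ is immediate from~\eqref{eq:alphac}.

\subsection{Failure of replica symmetry}
\begin{lemma}\label{lem:RSB}
If $\E[K(K-Z)_+]<0$, then $\alpha_c[K]<1/c_K$.
\end{lemma}
\begin{proof}
Integration by parts gives $c_K=\E[K(K-Z)_+]+\P(K>Z)$, so $\P(K>Z)>c_K$. Let $\xi^*=(K-B_1)_+$. Then $\Gamma_{\xi^*}'(t)=\E[\P(K>B_1\mid\mathcal F_t)^2]\to\P(K>Z)$ as $t\to1$. Choose $t_1<1$ with $\Gamma_{\xi^*}'>c_K$ on $[t_1,1)$. Put $k(t)=(t-t_1)_+$ and $\mathcal Q(\xi)=\int k\,\rmd\Gamma_\xi$. This is a quadratic form with $0\le\mathcal Q(\xi)\le\E\xi^2$, and $\mathcal Q(\xi^*)>c_K\int k$.

Let $D=1-\eps k$. Suppose $B_1+\xi\ge K$, and put $\rho=\|\xi-\xi^*\|_{L^2}$. Since $\xi^*$ is the point of least $L^2$ norm in this convex set, $\E\xi^2\ge c_K+\rho^2$. Hence
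\[
\|\xi\|_D^2\ge\E\xi^2+\eps\mathcal Q(\xi)\ge c_K+\rho^2+\eps\mathcal Q(\xi^*)-2\eps\rho\sqrt{c_K}\ge c_K+\eps\mathcal Q(\xi^*)-\eps^2c_K .
\]
On the other hand $\int1/D=1+\eps\int k+O(\eps^2)$. For small $\eps$, the ratio in~\eqref{eq:alphac} is below $1/c_K$.
\end{proof}

\paragraph{Proof of (c).} Here $K_x=-rS$ with $r=x/\sqrt{1-x^2}$. The function $c(r)=\E(-rS-Z)_+^2$ is convex, with $c(0)=1/2$. Also $c'(0)<0$, because $\E S=\E w'(G)>0$. By (b), $\alpha_\star=1/\min c>2$.

For $\alpha\in(2,\alpha_\star)$, let $r_0>0$ be the smaller root of $\alpha c(r)=1$, and let $x_0$ be the corresponding overlap. Then
\[
2\E[K_{x_0}(K_{x_0}-Z)_+]=r_0c'(r_0)<0,
\]
so $\alpha_c(x_0)<\alpha$ by Lemma~\ref{lem:RSB}. On a short closed interval $I$ just to the right of $x_0$, we have both $\alpha c_{K_x}<1$ and $\sup_I\alpha_c<\alpha$. So $\phi_{\RS}$ is finite on $I$, and Theorem~\ref{thm:main}(c) shows that $S_0(I)$ is empty w.o.p.

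\paragraph{Proof of (d).} At a minimizer of $x\mapsto c_{K_x}$ we have $\E[(K_x-Z)_+\partial_xK_x]=0$. By~\eqref{eq:dK},
\[
\E[K_x(K_x-Z)_+]=\kappa\sqrt{1-x^2}\,\E(K_x-Z)_+<0 .
\]
Lemma~\ref{lem:RSB} gives $\alpha_c(x)<\alpha_{\RS}$ at such points. At all other points, $\alpha_c(x)\le1/c_{K_x}<\alpha_{\RS}$. By compactness, $\alpha_\star<\alpha_{\RS}$. As $\alpha\uparrow\alpha_\star$, Lemma~\ref{lem:threshold} gives $\max\phi\to-\infty$, while $\sup\phi_{\RS}$ stays bounded below.\qed

\end{document}
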